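\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{Op}{Open problem}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\Sb}{\mathcal S}
\newcommand{\C}{\mathcal C}
\newcommand{\X}{\mathfrak X}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathrm d}

\title{External boundary control of rigid bodies and of the surrounding perfect fluid in two and three dimensions}
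\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider rigid bodies of arbitrary shapes moving in a perfect incompressible fluid, in a bounded domain of dimension two or three. A control acts on an arbitrarily small open part of the external boundary. We prove that, starting from any smooth fluid velocity, the bodies can be made to follow exactly any smooth collision-free motion, over any time interval. The only condition concerns bodies of revolution, and it is necessary. In three dimensions the control therefore has to prevent singularities, although the vorticity lying on the bodies cannot be removed. At the same time the fluid can be driven arbitrarily close, in $C^\infty$, to any final state that Kelvin's theorem allows near the uncontrolled components of the boundary. We give a sufficient condition for this state to be reached exactly, and we show that exact reachability fails in general. The proof combines impulsive controls with a description of the Lie algebra generated by potential flows along a curved wall.
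\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{The model without control}

Let $d\in\{2,3\}$ and let $\Omega\subset\R^d$ be a smooth, bounded, connected open set. It contains $N\geq0$ rigid bodies. Initially they occupy disjoint connected compact sets $\Sb_1(0),\dots,\Sb_N(0)$, which are closures of smooth open sets and carry positive mass densities $\rho_\kappa$.

A \emph{motion} is a smooth family $q(t)=(q_1(t),\dots,q_N(t))$, $t\in[0,T]$, of rigid displacements, with $q_\kappa(0)=\mathrm{Id}$, such that the sets $\Sb_\kappa(t):=q_\kappa(t)\Sb_\kappa(0)$ are disjoint and contained in $\Omega$. The fluid fills $\F(t):=\Omega\setminus\bigcup_\kappa\Sb_\kappa(t)$, which we assume to be connected. We denote by $n$ the normal pointing out of the fluid, and by $u_S:=q_\kappa'\circ q_\kappa^{-1}$ the velocity of the body $\kappa$. The velocity $u$ and the pressure $\pi$ of the fluid satisfy
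\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla)u+\nabla\pi=0,\quad \div u=0\ \text{ in }\F(t),\qquad u\cdot n=u_S\cdot n\ \text{ on }\partial\Sb_\kappa(t).
\end{equation}
A vector field is called \emph{rigid} if it has the form $\xi(x)=a+Ax$ with $A$ skew-symmetric. The balance of linear and angular momentum of the body $\kappa$ states that, for every rigid field $\xi$,
\begin{equation}\label{newton}
I_\kappa(t,\xi):=\int_{\Sb_\kappa(0)}\rho_\kappa(x)\,q_\kappa''(t)x\cdot\xi(q_\kappa(t)x)\,dx=\int_{\partial\Sb_\kappa(t)}\pi\,\xi\cdot n\,d\sigma .
\end{equation}
Without control the system is closed by the condition $u\cdot n=0$ on $\partial\Omega$.

\subsection{The control problem and the main results}

Let $\Sigma$ be a nonempty open subset of $\partial\Omega$. We now let the fluid cross $\Sigma$:
\begin{equation}\label{control}
u\cdot n=g\ \text{ on }\partial\Omega,\qquad g(t,\cdot)\in\C:=\Big\{g\in C_0^\infty(\Sigma):\ \int_\Sigma g\,d\sigma=0\Big\}.
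\end{equation}
As in \cite{Coron,Glass3D}, the incoming vorticity is also part of the control. It can be read off the solution, and we do not write it.

\begin{definition}
Fix a motion $q$. A \emph{state at time $t$} is a divergence-free field in $C^\infty(\overline{\F(t)};\R^d)$ whose normal trace is $u_S\cdot n$ on the bodies and $0$ on $\partial\Omega$. A \emph{fluid solution} is a pair $(u,g)$, smooth in $(t,x)$ up to the boundary, which satisfies \eqref{euler} and \eqref{control} for some smooth $\pi$. It is a \emph{controlled solution} if \eqref{newton} holds as well.
\end{definition}

There are two obstructions to controllability. First, the right-hand side of \eqref{newton} vanishes if $\xi$ is tangent to the body. Second, let $\Gamma(t)$ be the union of the boundaries $\partial\Sb_\kappa(t)$ and of the components of $\partial\Omega$ that do not meet $\Sigma$. Particles which start close enough to $\Gamma(0)$ remain close to $\Gamma(t)$, so Kelvin's theorem applies to the loops they form, whatever the control.

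\begin{definition}\label{defcomp}
A motion is \emph{admissible} if $I_\kappa(t,\xi)=0$ for all $\kappa$, all $t$ and all rigid fields $\xi$ tangent to $\partial\Sb_\kappa(t)$.

A state $u_1$ at time $T$ is \emph{compatible} with a state $u_0$ at time $0$ if there are a neighbourhood $\mathcal V$ of $\Gamma(0)$ in $\overline{\F(0)}$ and a smooth family $(X_t)_{t\in[0,T]}$ of diffeomorphisms of $\R^d$ with the following properties. One has $X_0=\mathrm{Id}$, $X_t(\Gamma(0))=\Gamma(t)$ and $X_t(\mathcal V)\subset\overline{\F(t)}$, each $X_t$ preserves volume on $\mathcal V$, and
\[
\oint_{X_T(c)}u_1\cdot dx=\oint_cu_0\cdot dx\quad\text{for every loop $c$ in }\mathcal V .
\]
\end{definition}

Every motion is admissible unless some body is invariant under a one-parameter group of rotations. For a homogeneous disk or ball the condition says that the angular velocity is constant, and it leaves the path of the centre free. Compatible states always exist, see \eqref{transported}.

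If a controlled solution joins $u_0$ to $u_1$, then $q$ is admissible and $u_1$ is compatible with $u_0$: take for $X_t$ the flow of a compactly supported smooth extension of $u$. Our main result is a converse.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and $T>0$. Let $q$ be an admissible motion on $[0,T]$, let $u_0$ be any state at time $0$, and let $u_1$ be a state at time $T$ compatible with $u_0$. For every $k\in\mathbb N$ and $\eps>0$ there is a controlled solution $(u,g)$ on $[0,T]$, in which the bodies follow exactly the motion $q$, such that
\[
u(0)=u_0,\qquad g(0)=g(T)=0,\qquad \|u(T)-u_1\|_{H^k(\F(T))}\leq\eps .
\]
\end{theorem}

Thus a motion can be realized if and only if it is admissible. Along such a motion, the reachable states and the compatible states have the same closure in $C^\infty$. No constraint is left in the energy norm.

\begin{corollary}\label{corL2}
For $k=0$, Theorem \ref{main} holds for every state $u_1$ at time $T$.
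\end{corollary}

The next two results concern the case $\eps=0$.

\begin{theorem}\label{exact}
Let $q$ be admissible, and let $u_0$ and $u_1$ be states at times $0$ and $T$ whose vorticities vanish near $\Gamma(0)$ and $\Gamma(T)$ respectively. If $d=2$, assume that they have the same circulation around each component of $\Gamma$. If $d=3$, assume that these components are simply connected. Then there is a controlled solution with $u(0)=u_0$ and $u(T)=u_1$.
\end{theorem}

\begin{theorem}\label{negative}
Let $d=2$ and $\Gamma(0)\neq\emptyset$. For every motion there are compatible states $u_0$ and $u_1$, with vorticities vanishing to infinite order on $\Gamma(0)$ and $\Gamma(T)$, which are not joined by any fluid solution.
\end{theorem}

\begin{remark}\label{irrot}
If $\curl u_0=0$, every admissible motion is also realized by an irrotational controlled solution whose total flux $\int_0^T\!\int_\Sigma|g|\,d\sigma dt$ is arbitrarily small. If moreover $q$ solves the uncontrolled irrotational system, with the circulations of $u_0$, near $t=0$ and near $t=T$, then $g\in C_0^\infty((0,T)\times\Sigma)$. This contains Theorem 1 and Remark 1 of \cite{GKS1}. See Section \ref{about}.
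\end{remark}

\noindent{\bf References.}
Glass, Kolumb\'an and Sueur \cite{GKS1} proved that the final position and velocity of one body in a planar irrotational flow can be controlled. In \cite{GKS2} they obtained exact trajectory tracking for several planar bodies, none of which is a disk, with bounded vorticity. This is the closest earlier result that we know. That paper lists the three-dimensional case and the preservation of the regularity of the vorticity among the remaining questions, and notes that its construction does not give a small flux. Theorem \ref{main} and Remark \ref{irrot} address these points. They also allow all shapes, and Theorem \ref{main} controls the fluid together with the bodies. Kolumb\'an treated a planar viscous fluid with Navier conditions \cite{K1} and the steady Stokes system \cite{K2}. Point vortices are tracked in \cite{AHY}.

For a fluid alone and $\Gamma=\emptyset$, exact controllability is due to Coron \cite{Coron} for $d=2$ and to Glass \cite{Glass3D} for $d=3$. Theorem \ref{exact} extends their results to the coupled system. For $d=2$ and $\Gamma\neq\emptyset$, approximate controllability was proved in $L^p$ in \cite{Coron}, and in $W^{1,p}$ and $W^{2,p}$, under conditions imposed by Kelvin's theorem, in \cite{GlassAdd}. To our knowledge Theorem \ref{main} is new even for $N=0$ when $\Gamma\neq\emptyset$. In three dimensions the difficulty is that the vorticity on $\Gamma$ cannot be flushed out of the domain, while smooth solutions can blow up at a wall \cite{CH}. Potential flows were used to move material curves and surfaces inside the fluid by Glass and Horsin \cite{GH2,GH3}. Here they have to act on the wall itself, at every order.

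\subsection{Generalizations and open problems}

Theorem \ref{main} concerns smooth data and open-loop controls, and it uses the incoming vorticity. It does not cover the merely bounded vorticities of \cite{GKS2}, nor does it provide the feedback law with zero incoming vorticity constructed there. It also leaves aside viscous fluids with no-slip conditions.

By Theorem \ref{negative}, Kelvin's theorem does not characterize the exactly reachable states, and we have no description of them. The following case is the nearest to Theorem \ref{exact}.

\begin{Op}
Let $d=3$, and let the components of $\Gamma$ have arbitrary genus. Are two compatible states whose vorticities vanish near $\Gamma$ always joined by a controlled solution?
\end{Op}

\subsection{Plan of the paper and main ideas behind the proof of Theorem \ref{main}}

The motion $q$ is fixed throughout, so the fluid domain is known. In Section \ref{reform} we write the Euler equation as a transport equation for a $1$-form, and Newton's equations as a differential equation for finitely many moments of the control.

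In Section \ref{reduction} we show that any fluid solution can be turned into a nearby controlled solution. Following the impulsive strategy of \cite{GKS1}, we use the quadratic dependence of the force on the control. A train of short pulses, small in $L^1$ in time but not in $L^2$, supplies the missing force on average and hardly affects the fluid. The remaining error is cancelled exactly by means of the term of the force which is linear in $\partial_tg$.

In Section \ref{fluid} we construct the fluid solution. We let the fluid evolve freely for a short time. We then undo the deformation that it has undergone near $\Gamma$ with a very fast potential flow, and we reset it away from $\Gamma$ by Coron's flushing method \cite{Coron}. This brings the fluid back near a fixed smooth path of states. The process can be repeated with a uniform time step, so no singularity forms.

Section \ref{design} derives the required properties of the controls from unique continuation. Section \ref{lie} is the main step. It shows that potential flows can approximate, to any order along $\Gamma$, every volume-preserving deformation. The use of Lie brackets in groups of diffeomorphisms is classical, see \cite{AC,AK}. Along a flat wall, brackets of potential fields create no shear, because they respect the reflection across the wall. They do create shear where the wall is curved, and a closed wall is curved somewhere. Theorems \ref{exact} and \ref{negative} are proved in Section \ref{secexact}.

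\section{Reformulation of the equations}\label{reform}

\subsection{The fluid equation as a transport equation}

We embed $\overline\Omega$ in a large flat torus $\T$. By integrating a cut-off of $u_S$ we obtain a smooth family of diffeomorphisms $\chi_t$ of $\T$ with $\chi_0=\mathrm{Id}$, $\chi_t=q_\kappa(t)$ near $\Sb_\kappa(0)$, and $\chi_t=\mathrm{Id}$ near $\T\setminus\Omega$. Let $E_0$ be a linear extension operator from $\overline{\F(0)}$ to $\T$ which is bounded on every $H^s$, $s\in\mathbb N$ \cite{Seeley}. We set $E_tv:=(E_0(v\circ\chi_t))\circ\chi_t^{-1}$, componentwise.

The $1$-form associated with a vector field $v$ is denoted by $v^\flat$. For a $1$-form $m$ we write $\varphi^*m$ and $\varphi_*m$ for its pull-back and push-forward by a diffeomorphism $\varphi$. Its Lie derivative along $w$ is $(L_wm)_i=\sum_j(w_j\partial_jm_i+m_j\partial_iw_j)$. We use the following objects on $\F(t)$.
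\begin{itemize}
\item $P_tm$ is the $L^2$ projection of $m|_{\F(t)}$ onto the divergence-free fields tangent to $\partial\F(t)$. The form $(P_tm)^\flat-m$ is exact, and $P_t$ annihilates exact forms.
\item $U(t)$ is the gradient of a harmonic function and has normal trace $u_S\cdot n$ on the bodies and $0$ on $\partial\Omega$.
\item For $g\in\C$, $\alpha_t[g]$ is the harmonic function with zero mean whose normal derivative is $g$ on $\Sigma$ and $0$ on $\partial\F(t)\setminus\Sigma$.
\end{itemize}
After composition with $\chi_t$, these objects solve Neumann problems with smooth coefficients in a fixed domain. Hence they are smooth in $(t,x)$ when the data are, and elliptic estimates are uniform in $t$. For any state $u_0$ at time $0$, the state
\begin{equation}\label{transported}
U(T)+P_T\big((\chi_T)_*u_0^\flat\big)
\end{equation}
is compatible with $u_0$, with $X_t=\chi_t$.

We combine Weber's formula (see \cite{Constantin}) with an extension of the transporting field (see \cite{BF}). Consider the following system for a $1$-form $m$ on $\T$:
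\begin{equation}\label{weber}
\partial_tm+L_{E_tu}m=f\ \text{ in }\T,\qquad u=U+P_tm+\nabla\alpha_t[g]\ \text{ in }\F(t).
\end{equation}

\begin{lemma}\label{lemweber}
If $(m,g,f)$ is smooth, solves \eqref{weber}, and $f(t)$ is exact on $\overline{\F(t)}$ for each $t$, then $(u,g)$ is a fluid solution. Every fluid solution is obtained in this way, with $m=E_tu^\flat$.
\end{lemma}

\begin{proof}
Since $L_uu^\flat=((u\cdot\nabla)u)^\flat+\frac12\dd|u|^2$, the Euler equation says that $(\partial_t+L_u)u^\flat$ is exact. The form $u^\flat-m$ is exact in $\F(t)$, and $\partial_t+L_u$ commutes with $\dd$. This proves the first claim. For the second one, define $f$ by the first equation of \eqref{weber}. The second equation holds because $u-P_tu^\flat$ is a harmonic gradient with the same normal trace as $u$.
\end{proof}

\subsection{The solid equations as an ODE for the control}

For each body choose a basis of a complement, in the space of rigid fields, of the fields tangent to $\partial\Sb_\kappa(0)$, and push it forward by $q_\kappa(t)$. Call $\xi_1(t),\dots,\xi_p(t)$ the fields obtained for all the bodies. If $\xi_j$ belongs to the body $\kappa$, set $I_j(t):=I_\kappa(t,\xi_j(t))$, and let $K_j$ be equal to $\xi_j\cdot n$ on $\partial\Sb_\kappa(t)$ and to $0$ on the rest of $\partial\F(t)$. The functions $K_j$ are linearly independent and have zero mean. If $q$ is admissible, \eqref{newton} is equivalent to the $p$ equations $I_j=\int_{\partial\F(t)}\pi K_j\,d\sigma$.

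Let $\Phi_j$ be the Kirchhoff potential, that is, the harmonic function with zero mean such that $\partial_n\Phi_j=K_j$. Define $\ell_t:\C\to\R^p$ by
\[
(\ell_tg)_j:=\int_\Sigma g\,\Phi_j\,d\sigma=\int_{\partial\F(t)}\alpha_t[g]\,K_j\,d\sigma .
\]
For a fluid solution, Green's formula gives
\[
\int_{\partial\F}\pi K_j\,d\sigma=-\int_\F\big(\partial_tu+(u\cdot\nabla)u\big)\cdot\nabla\Phi_j,\qquad
\int_\F u\cdot\nabla\Phi_j=(\ell_tg)_j+\int_\F U\cdot\nabla\Phi_j .
\]
We differentiate the second identity in time and obtain the following statement.

\begin{lemma}\label{lemnewton}
Let $q$ be admissible. A fluid solution is a controlled solution if and only if
\begin{equation}\label{ode}
\frac d{dt}\big(\ell_tg(t)\big)=R_t(u(t)),
\end{equation}
where
\[
R_t(u)_j:=-I_j-\frac d{dt}\int_\F U\cdot\nabla\Phi_j+\int_\F u\cdot\partial_t\nabla\Phi_j+\int_{\partial\F}(U\cdot n)\,u\cdot\nabla\Phi_j\,d\sigma-\int_\F((u\cdot\nabla)u)\cdot\nabla\Phi_j .
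\]
\end{lemma}

The map $R_t$ is a polynomial of degree two on $H^1(\F(t))$, bounded uniformly in $t$. Its quadratic part, evaluated at $\nabla\alpha_t[g]$, is
\[
Q_t(g):=\Big(-\frac12\int_{\partial\F(t)}|\nabla\alpha_t[g]|^2K_j\,d\sigma\Big)_{1\leq j\leq p}.
\]

\subsection{Basic estimates}

For an integer $s\geq2$ set $|m|_s:=\|m\|_{H^s(\T)}+\|\dd m\|_{H^s(\T)}$. The div-curl estimate $\|v\|_{H^{s+1}}\leq C(\|\curl v\|_{H^s}+\|v\|_{L^2})$, valid for divergence-free fields tangent to the boundary (see \cite{BB}), gives
\begin{equation}\label{elliptic}
\|E_tP_tm\|_{H^{s+1}}\leq C|m|_s .
\end{equation}
If $\partial_tm+L_wm=f$, then $\partial_t\dd m+L_w\dd m=\dd f$. The usual commutator estimates and the embedding $H^2\subset L^\infty$ therefore yield
\begin{equation}\label{tame}
\frac d{dt}|m|_s\leq C\big(\|w\|_{H^3}|m|_s+\|w\|_{H^{s+1}}|m|_2\big)+|f|_s .
\end{equation}
Moreover $|L_wm|_s\leq C\|w\|_{H^{s+1}}|m|_{s+1}$. Hence, if also $\partial_t\bar m+L_{\bar w}\bar m=f$, then
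\begin{equation}\label{diff}
\frac d{dt}|m-\bar m|_s\leq C\|w\|_{H^{s+1}}|m-\bar m|_s+C\|w-\bar w\|_{H^{s+1}}|\bar m|_{s+1}.
\end{equation}

\begin{lemma}\label{cauchy}
Let $f,\gamma,Y,Z_1,\dots,Z_p$ be given smooth data. For any smooth initial value, the system
\[
\partial_tm+L_{E_tu}m=f,\qquad b'=R_t(u)+\gamma(t),\qquad u=Y+P_tm+\sum_jb_jZ_j,
\]
with $b(t)\in\R^p$, has a unique maximal smooth solution. It depends continuously on the data, and it persists as long as $|m|_2+|b|$ stays bounded. The same holds without the unknown $b$. It also holds for several transported forms $m_l$, when $P_tm$ is replaced by $P_t(\sum_l\mu_l(t)m_l)$ with smooth $\mu_l$.
\end{lemma}

\begin{proof}
Define iterates by solving the two evolution equations with $u$ computed from the previous iterate. By \eqref{elliptic} and \eqref{tame}, they are bounded for $|m|_3+|b|$ on an interval whose length depends only on the initial value of this quantity and on the data. By \eqref{diff} they converge for $|m|_2+|b|$. Once this last quantity is bounded, \eqref{tame} is linear in $|m|_s$. This gives bounds for all $s$ on the same interval, and the continuation criterion. Regularity in time follows from the equations. Uniqueness and continuous dependence follow from \eqref{diff}.
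\end{proof}

\section{Reduction to the case where the motion of the bodies is imposed}\label{reduction}

Theorem \ref{main} is an immediate consequence of the two statements below. The first one is proved in Section \ref{fluid}, and the second one in this section.

\begin{theorem}\label{thfluid}
Let $q$ be any motion and let $u_1$ be compatible with $u_0$. For every $k$ and $\eps>0$ there is a fluid solution on $[0,T]$ with $g\in C_0^\infty((0,T)\times\Sigma)$, $u(0)=u_0$ and $\|u(T)-u_1\|_{H^k}\leq\eps$.
\end{theorem}

\begin{theorem}\label{thforce}
Let $q$ be admissible and let $(\bar u,\bar g)$ be a fluid solution on $[0,T]$. For every $k$ and $\eps>0$ there is a controlled solution $(u,g)$ with $u(0)=\bar u(0)$, $g(0)=\bar g(0)$, $g(T)=\bar g(T)$ and
\[
\int_0^T\|u-\bar u\|_{H^k}\,dt+\|u(T)-\bar u(T)\|_{H^k}\leq\eps .
\]
\end{theorem}

We may assume that $N\geq1$. The spatial profiles of the control are given by the next proposition, proved in Section \ref{design}.

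\begin{proposition}\label{profiles}
There are smooth maps $e_1,\dots,e_p,a_1,\dots,a_J$ from $[0,T]$ to a finite-dimensional subspace of $\C$ with the following properties.
\begin{enumerate}
\item[(i)] The vectors $\ell_te_j(t)$ form the canonical basis of $\R^p$, and $\ell_ta_i(t)=0$.
\item[(ii)] If $\mathcal B$ is a closed ball and $\widetilde D:[0,T]\times\mathcal B\to\R^p$ is smooth, there are smooth positive functions $\lambda_i$ such that $\sum_i\lambda_i(t,c)\,Q_t(a_i(t))=\widetilde D(t,c)$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thforce}}\label{proofforce}

Let $\bar m$ and $f$ be associated with $(\bar u,\bar g)$ by Lemma \ref{lemweber}. Let $D(t):=\frac d{dt}(\ell_t\bar g)-R_t(\bar u)$ be the defect in \eqref{ode}. Fix $s\geq\max(2,k)$.

\medskip\noindent{\bf 1. The pulses.}
Let $r,\tau>0$ be small, and let $\zeta\in C_0^\infty((T-\tau,T))$ be nonnegative with integral $1$. Apply Proposition \ref{profiles} to $\widetilde D(t,c):=D(t)+\zeta(t)c$, where $c\in\R^p$ and $|c|\leq r$.

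Divide $[0,T]$ into $\nu$ equal intervals. In the interior of each one, place $J$ smooth bumps with disjoint supports of length at most $\nu^{-2}$, the square of each bump having integral $T/\nu$. Let $\beta_{\nu,i}$ be the sum of the $i$-th bumps. Then $\|\beta_{\nu,i}\|_{L^1}\leq(T/\nu)^{1/2}$, and $\int_0^t(\beta_{\nu,i}^2-1)\phi=O(\|\phi\|_{C^1}/\nu)$ for every function $\phi$, uniformly in $t$. Set
\[
h_\nu(t):=\sum_i\beta_{\nu,i}(t)\sqrt{\lambda_i(t,c)}\,a_i(t),\qquad \eta_\nu(t):=\|\nabla\alpha_t[h_\nu(t)]\|_{H^{s+1}} .
\]
We have $\ell_th_\nu=0$. Since the supports of the $\beta_{\nu,i}$ are disjoint,
\begin{equation}\label{pulses}
\int_0^T\eta_\nu\,dt+\sup_{t\in[0,T]}\Big|\int_0^t\big(Q_{t'}(h_\nu)-D-\zeta c\big)\,dt'\Big|=o(1).
\end{equation}
Here and below $o(1)$ tends to $0$ as $\nu\to\infty$, uniformly in $c$, for fixed $r$ and $\zeta$.

\medskip\noindent{\bf 2. The exact correction.}
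We look for a control of the form
\[
g:=\bar g+h_\nu+\sum_jb_j(t)e_j(t).
\]
For such a control, \eqref{ode} reads
\begin{equation}\label{eqb}
b'=R_t(u)-R_t(\bar u)-D .
\end{equation}
We solve \eqref{weber} and \eqref{eqb} together, with $m(0)=\bar m(0)$ and $b(0)=0$, by Lemma \ref{cauchy}. As long as the solution exists, $(u,g)$ is a controlled solution.

Let $y:=|m-\bar m|_s+|b|$. By \eqref{elliptic},
\begin{equation}\label{ubar}
\|u-\bar u-\nabla\alpha_t[h_\nu]\|_{H^{s+1}}\leq Cy .
\end{equation}
As long as $y\leq1$, estimate \eqref{diff} and the expansion of the polynomial $R_t$ give
\begin{equation}\label{errors}
\frac d{dt}|m-\bar m|_s\leq C(y+\eta_\nu),\qquad |R_t(u)-R_t(\bar u)-Q_t(h_\nu)|\leq C(y+\eta_\nu),
\end{equation}
with $C$ independent of $r,\tau,\nu$ and $c$. Using \eqref{pulses} we obtain
\[
y(t)\leq C\int_0^ty+r\int_0^t\zeta+o(1).
\]
Take $r$ such that $re^{CT}\leq1/2$. By Gronwall's lemma, for large $\nu$ the solution exists on $[0,T]$ and satisfies
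\begin{equation}\label{boundy}
y=o(1)\ \text{ on }[0,T-\tau],\qquad y\leq e^{CT}r+o(1)\ \text{ on }[0,T].
\end{equation}

\medskip\noindent{\bf 3. The final value of the control.}
By \eqref{pulses}, \eqref{eqb}, \eqref{errors} and \eqref{boundy},
\[
|b(T)-c|\leq C\tau e^{CT}r+o(1).
\]
This is at most $r/2$ if $\tau$ is small and $\nu$ is large. The continuous map $c\mapsto c-b(T)$ then sends the ball $\{|c|\leq r\}$ into itself. As in \cite{GR,GKS1}, we conclude by Brouwer's theorem: there is $c$ for which $b(T)=0$. Since $h_\nu$ vanishes near $0$ and $T$, we have $g=\bar g$ at both times. Finally \eqref{pulses}, \eqref{ubar} and \eqref{boundy} give the required estimate if $r$ is chosen small and then $\nu$ large. \qed

\subsection{About Corollary \ref{corL2} and Remark \ref{irrot}}\label{about}

Let $u_1$ be any state at time $T$, and let $v$ be the state \eqref{transported}. Let $\zeta_\delta$ be a smooth function with values in $[0,1]$, equal to $1$ near $\Gamma(T)$ and supported within distance $\delta$ of it. The state $u_1+P_T(\zeta_\delta(v-u_1)^\flat)$ differs from $v$ by a gradient near $\Gamma(T)$, so it is compatible with $u_0$. It tends to $u_1$ in $L^2$ as $\delta\to0$. This proves Corollary \ref{corL2}.

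Now let $m^\star$ be a closed $1$-form on $\overline{\F(0)}$ and set
\begin{equation}\label{ustar}
u^\star(t):=U(t)+P_t\big((\chi_t)_*m^\star\big).
\end{equation}
This field is irrotational. By Cartan's formula $\partial_t((\chi_t)_*m^\star)$ is exact, so $\partial_tu^\star$ is a gradient. Hence $u^\star+\nabla\alpha_t[g]$ is a fluid solution for every smooth $g$.

If $\curl u_0=0$, take $m^\star=u_0^\flat$. Repeat the proof above with $(\bar u,\bar g)=(u^\star,0)$ and $u=u^\star+\nabla\alpha_t[g]$, without the unknown $m$. This yields an irrotational controlled solution with $\int_0^T\|u-u^\star\|_{H^1}\,dt$ small, hence with a small flux. Equation \eqref{eqb} is now an ODE for $b$, and $b(0)=b(T)=0$. If $q$ solves the uncontrolled system near $0$ and $T$, then $D$ vanishes there, as does $h_\nu$. By uniqueness so does $b$. This proves Remark \ref{irrot}. To recover \cite[Theorem 1]{GKS1}, choose a motion which follows the uncontrolled dynamics from the initial data for a short time, and which follows it into the final data for a short time.

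\section{Control of the fluid along an imposed motion. Proof of Theorem \ref{thfluid}}\label{fluid}

\subsection{Two properties of potential flows}

Let $\X(t)$ be the space of smooth vector fields on $\T$ which are tangent to $\Gamma(t)$ and whose divergence vanishes to infinite order on $\Gamma(t)$. Let $\mathcal D(t)$ be the group of time-one maps of smooth non-autonomous fields with values in $\X(t)$. Since $\chi_t$ is an isometry near $\Gamma(0)$, we have $\mathcal D(t)=\chi_t\mathcal D(0)\chi_t^{-1}$.

For states $v$ and $v'$ at times $t$ and $t'$, we write $v\sim v'$ if there is $\varphi\in\mathcal D(0)$ such that
\[
(\chi_{t'}\varphi\chi_t^{-1})^*v'^\flat-v^\flat\ \text{ is exact in a neighbourhood of $\Gamma(t)$ in }\overline{\F(t)}.
\]
This is an equivalence relation. Compatible states are equivalent. Indeed, the generator of $\chi_t^{-1}X_t$, cut off away from $\Gamma(0)$, belongs to $\X(0)$. In particular, by Kelvin's theorem, two states joined by a fluid solution are equivalent.

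Fix a time $t_0$ and omit it from the notation. For $g\in\C$ set $V_g:=E\nabla\alpha[g]\in\X$. Let $G_0$ be the group generated by the flows $e^{V_g}$, $g\in\C$. The next two propositions are proved in Sections \ref{design} and \ref{lie}.

\begin{proposition}\label{exit}
For every $x\in\T\setminus\Gamma$ there is $\psi\in G_0$ such that $\psi(x)\notin\overline\F$.
\end{proposition}

\begin{proposition}\label{density}
Every $\varphi\in\mathcal D$ is a limit in $C^\infty(\T)$ of diffeomorphisms each of which coincides near $\Gamma$ with an element of $G_0$.
\end{proposition}

\subsection{Fast return to a reference path}\label{fast}

Define the smooth path of states
\[
\hat u(t):=U(t)+P_t\big((\chi_t\chi_T^{-1})_*u_1^\flat\big).
\]
It satisfies $\hat u(T)=u_1$ and $\hat u(t)\sim u_1\sim u_0$. It need not solve the Euler equation.

\begin{lemma}\label{return}
Let $t_0<T$, let $v\sim\hat u(t_0)$ be a state at time $t_0$, and let $s\geq2$ and $\eps>0$. For all small $\delta>0$ there is a fluid solution on $[t_0,t_0+\delta]$ such that $g\in C_0^\infty((t_0,t_0+\delta)\times\Sigma)$, $u(t_0)=v$ and $\|(u-\hat u)(t_0+\delta)\|_{H^{s+1}}\leq\eps$.
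\end{lemma}

\begin{proof}
{\bf 1. The target.} Let $m^0:=Ev^\flat$. There is $\varphi\in\mathcal D$ such that $\hat u(t_0)^\flat-\varphi_*m^0$ is exact near $\Gamma$ in $\overline\F$. Subtract the differential of a cut-off potential and extend the result to $\T$. This gives a form $f^1$, vanishing near $\Gamma$, such that $m^1:=\varphi_*m^0+f^1$ satisfies $U+Pm^1=\hat u(t_0)$. By Proposition \ref{density}, $m^1$ can be approximated arbitrarily well for $|\cdot|_s$ by a form
\[
m^2=\psi_*m^0+f^2,\qquad \psi\in G_0,\quad f^2\text{ vanishing near }\Gamma .
\]

{\bf 2. A linear model.} Consider the equation
\begin{equation}\label{model}
\partial_\theta\bar M+L_{V_{\bar g(\theta)}}\bar M=\bar f(\theta),\qquad\theta\in[0,1],\qquad\bar M(0)=m^0,
\end{equation}
with controls $\bar g\in C_0^\infty((0,1);\C)$ and $\bar f\in C_0^\infty((0,1)\times(\T\setminus\overline\F))$. On successive subintervals we can perform two operations. With $\bar f=0$ we can push $\bar M$ forward by any element of $G_0$. With $\bar g=0$ we can add to $\bar M$ any form supported in $\T\setminus\overline\F$.

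By Proposition \ref{exit} and a partition of unity, $f^2$ is a finite sum of forms $f_l$ such that $\psi_l(\supp f_l)\cap\overline\F=\emptyset$ for some $\psi_l\in G_0$. We first apply $\psi$. Then, for each $l$, we apply $\psi_l$, add $(\psi_l)_*f_l$, and apply $\psi_l^{-1}$. In this way $\bar M(1)=m^2$.

{\bf 3. Compression in time.} Write $t=t_0+\delta\theta$ and solve \eqref{weber} with
\[
g(t)=\delta^{-1}\bar g(\theta),\qquad f(t)=\delta^{-1}\bar f(\theta),\qquad m(t_0)=m^0 .
\]
For small $\delta$ the form $f(t)$ vanishes on $\overline{\F(t)}$, so we obtain a fluid solution starting from $v$. The form $M(\theta):=m(t)$ solves
\[
\partial_\theta M+L_WM=\bar f,\qquad W=E_t\nabla\alpha_t[\bar g(\theta)]+\delta E_t(U+P_tM).
\]
We have $\|W-V_{\bar g(\theta)}\|_{H^{s+1}}\leq C\delta(1+|M|_s)$. By \eqref{diff} and Gronwall's lemma, for small $\delta$ the solution exists for $\theta\in[0,1]$ and $|M-\bar M|_s=O(\delta)$.

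The smooth paths $\hat u(t)$ and $U(t)+P_tm^1$ agree at $t_0$. Therefore, by \eqref{elliptic},
\[
\|(u-\hat u)(t_0+\delta)\|_{H^{s+1}}\leq C|m^2-m^1|_s+O(\delta),
\]
where the constant $C$ does not depend on $m^2$. We choose $m^2$ first and then $\delta$.
\end{proof}

\subsection{Iteration}

We may assume that $k\geq3$ and $\eps\leq1$. We claim that there is $\tau>0$ with the following property. If $t_1<T$ and $v$ is a state with $\|v-\hat u(t_1)\|_{H^{k+1}}\leq\eps/2$, then there is a fluid solution with $g=0$ and $u(t_1)=v$ on $[t_1,\min(t_1+\tau,T)]$, and it satisfies $\|u-\hat u\|_{H^k}\leq\eps$ on this interval.

Indeed, solve \eqref{weber} with $f=0$, $g=0$ and $m(t_1)=E_{t_1}v^\flat$. The quantity $|m(t_1)|_k$ is bounded independently of $t_1$ and $v$. By \eqref{elliptic}, \eqref{tame} and Lemma \ref{cauchy}, the solution exists on an interval of uniform length, and $u$ is uniformly bounded there in $H^{k+1}$. By \eqref{euler} and the Neumann problem for the pressure, $\partial_tu$ is uniformly bounded in $H^k$. Hence $t\mapsto\|u-\hat u\|_{H^k(\F(t))}$ is uniformly Lipschitz, and the claim follows.

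Starting from $u_0$, we alternate Lemma \ref{return}, with $s=k$, accuracy $\eps/2$ and $t_0+\delta<T$, and the uncontrolled evolution just described. The lemma applies at each round, since the current state is equivalent to $u_0$ and hence to $\hat u(t_0)$. After at most $T/\tau+1$ rounds we reach time $T$, at the end of an uncontrolled phase. Thus $\|u(T)-u_1\|_{H^k}\leq\eps$.

Near each junction $g$ vanishes. The Euler equation and the Neumann problem for the pressure then determine all time derivatives of $u$ at the junction from the value of $u$ at that time. The pieces therefore form a smooth solution. This proves Theorem \ref{thfluid}. \qed

\section{Design of the controls by unique continuation. Proof of Propositions \ref{profiles} and \ref{exit}}\label{design}

The following lemma is of Runge type. Similar statements are used in \cite{Coron,Glass3D,GKS1}. The time is fixed and omitted.

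\begin{lemma}\label{runge}
\begin{enumerate}
\item[(i)] The functions $\alpha[g]|_\Gamma+c$, with $g\in\C$ and $c\in\R$, are dense in $C^\infty(\Gamma)$.
\item[(ii)] The space $\{\nabla\alpha[g](x):g\in\C\}$ is $\R^d$ if $x\in\F$, and $T_x\partial\Omega$ if $x\in\partial\Omega\setminus\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be one of the following: a distribution on $\Gamma$ with $\langle\mu,1\rangle=0$; a tangential derivative of the Dirac mass at $x\in\partial\Omega\setminus\Sigma$; a directional derivative of the Dirac mass at $x\in\F$. By the Hahn--Banach theorem it suffices to show that $\mu=0$ if $\langle\mu,\alpha[g]\rangle=0$ for all $g\in\C$.

Let $\phi$ solve, by transposition, the Neumann problem in $\F$ with $\mu$ as boundary datum in the first two cases, and as interior source in the third. Away from $\supp\mu$, the function $\phi$ is harmonic and smooth up to the boundary, with $\partial_n\phi=0$. Moreover $\langle\mu,\alpha[g]\rangle=\int_\Sigma g\phi\,d\sigma$. So $\phi$ is constant on $\Sigma$. By uniqueness for the Cauchy problem for the Laplacian, $\phi$ is constant on the connected set $\F\setminus\supp\mu$. In the first two cases this gives $\mu=0$. It does so in the third case too, since a nonzero dipole has an unbounded potential.
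\end{proof}

\begin{proof}[Proof of Proposition \ref{profiles}]
Suppose that $c\in\R^p$ is orthogonal to the range of $\ell_t$, and let $K_c:=\sum c_jK_j$. This function has zero mean and is supported in $\Gamma(t)$. Lemma \ref{runge}(i) gives $K_c=0$, so $c=0$. Thus $\ell_t$ is onto. By compactness there is a finite-dimensional subspace of $\C$ on which $\ell_t$ is onto for every $t$. A smooth right inverse provides the $e_j(t)$. Then
\[
\Pi_tg:=g-\sum_j(\ell_tg)_je_j(t)
\]
is a projection onto $\ker\ell_t$.

Fix $t$. We show that $\{Q_t(\Pi_tg):g\in\C\}$ lies in no closed half-space $\{c\cdot x\leq0\}$, $c\neq0$. The function $K_c$ is nonzero and has zero mean, so it is negative on a small open patch of $\Gamma(t)$. Choose a nonzero smooth function $f$, compactly supported in this patch, which satisfies the $p$ linear conditions $\int fK_j\,d\sigma=0$. By Lemma \ref{runge}(i) there are $g_\nu$ with $\alpha_t[g_\nu]\to f$ in $C^\infty(\Gamma(t))$, up to constants. Then $\ell_tg_\nu\to0$. Since the normal derivatives vanish on $\Gamma(t)$,
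\[
c\cdot Q_t(\Pi_tg_\nu)\longrightarrow-\frac12\int_{\Gamma(t)}|\nabla_\Gamma f|^2K_c\,d\sigma>0 .
\]

By compactness of $[0,T]\times\{|c|=1\}$ there are $g_1,\dots,g_J\in\C$ such that, for every $t$, the vectors $Q_t(a_i(t))$, with $a_i(t):=\Pi_tg_i$, lie in no closed half-space of this kind. In other words the linear map $A(t):\lambda\mapsto\sum_i\lambda_iQ_t(a_i(t))$ sends $[0,\infty)^J$ onto $\R^p$. It therefore has a smooth right inverse $A(t)^\dagger$.

Writing $-A(t)(1,\dots,1)$ as the image of a nonnegative vector, we see that $\ker A(t)$ contains a vector with positive entries. Its orthogonal projection on $\ker A(t')$ still has positive entries for $t'$ near $t$. A partition of unity then gives a smooth $\lambda^0(t)\in\ker A(t)$ with positive entries. It remains to take $\lambda:=A^\dagger\widetilde D+C\lambda^0$ with $C$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exit}]
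Suppose that the orbit $\mathcal O$ of $x$ under $G_0$ is contained in $\overline\F$. For $y\in\Sigma$ choose $g$ with $g(y)>0$. The flow of $V_g$ carries a neighbourhood of $y$ out of $\overline\F$. Hence $\overline{\mathcal O}\cap\Sigma=\emptyset$.

Let $Y:=\F$ if $x\in\F$. Otherwise let $Y$ be the component of $\partial\Omega$ containing $x$, which meets $\Sigma$ because $x\notin\Gamma$. Let $y\in Y\cap\overline{\mathcal O}$. Since $y\notin\Sigma$, each $V_g$ is tangent to $Y$ near $y$, and these fields span $T_yY$ by Lemma \ref{runge}(ii). By the inverse function theorem the orbit of $y$ contains a neighbourhood of $y$ in $Y$. This orbit then meets $\mathcal O$, so it equals $\mathcal O$. Thus $\mathcal O\cap Y$ is open and closed in $Y$, and $Y\subset\mathcal O$. But $\overline Y$ meets $\Sigma$, a contradiction.
\end{proof}

\section{Potential flows near the uncontrolled boundary. Proof of Proposition \ref{density}}\label{lie}

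\subsection{Reduction to a statement on jets}

We may assume that $\Gamma\neq\emptyset$. Let $G_1$ be the group generated by $G_0$ and by the flows of the smooth fields which vanish near $\Gamma$. All the generators preserve $\Gamma$. Deleting the factors of the second kind, we see that each element of $G_1$ coincides near $\Gamma$ with an element of $G_0$. Let $G$ be the closure of $G_1$ in the group of diffeomorphisms of $\T$, with the $C^\infty$ topology. We have to prove that $\mathcal D\subset G$. Set
\[
\g:=\{V\in\X:\ e^{\theta V}\in G\text{ for all }\theta\in\R\}.
\]

We use the following standard fact (see \cite[Lemma 8.10]{AS}). If non-autonomous fields $V_\nu(\theta)$, piecewise continuous in $\theta\in[0,1]$, are bounded in $C^\infty(\T)$, and if $\int_0^\theta V_\nu\to\int_0^\theta V$ in $C^\infty(\T)$ uniformly in $\theta$, then their flows converge to the flow of $V$ in $C^\infty(\T)$.

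It follows that $\g$ is closed. It is a vector space, as one sees by switching rapidly between two fields. The flow of a smooth non-autonomous field with values in $\g$ lies in $G$, by piecewise constant approximation. Finally, if $V,V'\in\g$, then $(e^{\theta V})_*V'\in\g$: this field belongs to $\X$, and its flow is conjugate in $G$ to that of $V'$. Differentiating in $\theta$ shows that $\g$ is a Lie algebra. Proposition \ref{density} is thus reduced to the equality
\begin{equation}\label{goal}
\g=\X .
\end{equation}

Near $\Gamma$ we use coordinates $(y,z)$, where $y$ is the nearest point of $\Gamma$ and $z$ is the signed distance to $\Gamma$.

\begin{lemma}\label{jets}
Let $V\in\X$ and $V_\nu\in\g$. If every derivative of $V-V_\nu$, including that of order zero, tends to $0$ uniformly on $\Gamma$, then $V\in\g$.
\end{lemma}

\begin{proof}
Fix $k$. Let $Z_\nu$ be the Taylor polynomial of order $k$ in $z$ of $V-V_\nu$, multiplied by a fixed cut-off equal to $1$ near $\Gamma$. Then $Z_\nu\to0$ in $C^k(\T)$. The field $V-V_\nu-Z_\nu$ is $O(z^{k+1})$, so it is a limit in $C^k$ of fields vanishing near $\Gamma$, and these belong to $\g$. Hence $V$ is in the $C^k$ closure of $\g$ for every $k$.
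\end{proof}

Let $\X_k$ be the space of fields in $\X$ whose $y$-component is $O(z^k)$. The normal component of such a field is determined to infinite order by the condition on the divergence. This gives
\begin{equation}\label{symbol}
V=\big(z^kw+O(z^{k+1})\big)-\Big(\frac{z^{k+1}}{k+1}\div w+O(z^{k+2})\Big)\partial_z ,
\end{equation}
where $w$ belongs to the space $\mathrm{Vect}(\Gamma)$ of smooth tangent fields on $\Gamma$. Here and below, $\div$ and $\nabla$ applied to objects defined on $\Gamma$ are the intrinsic operators. We call $w$ the \emph{$k$-symbol} of $V$, and we denote by $\mathfrak s_k$ the space of $k$-symbols of the elements of $\g\cap\X_k$. We shall prove that
\begin{equation}\label{allsymbols}
\mathfrak s_k=\mathrm{Vect}(\Gamma)\quad\text{for all }k\geq0 .
\end{equation}
Given $V\in\X$, one then finds by induction $V_k\in\g$ with $V-V_k\in\X_k$. Lemma \ref{jets} gives $V\in\g$, which is \eqref{goal}.

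\subsection{Order zero and the role of curvature}

Write the $y$-component of $V\in\X$ as $w+zv+O(z^2)$. Let $\mathfrak j$ be the space of the pairs $(w,v)$ obtained from the elements of $\g$. Thus $\mathfrak s_0$ is the set of first components of $\mathfrak j$, and $\mathfrak s_1=\{v:(0,v)\in\mathfrak j\}$. The normal component of $V$ is $(-z\div w+O(z^2))\partial_z$. Hence the bracket of two fields with pairs $(w,v)$ and $(w',v')$ has the pair
\begin{equation}\label{bracket}
\big([w,w'],\ w\bullet v'-w'\bullet v\big),\qquad\text{where }\ w\bullet v:=[w,v]-(\div w)\,v .
\end{equation}

For $f\in C^\infty(\Gamma)$, the gradient of $y\mapsto f(y)$ for the metric of the parallel surface at distance $z$ is $\nabla f+zB\nabla f+O(z^2)$. Here $B$ is, up to sign, twice the shape operator of $\Gamma$. It is symmetric. Each component of $\Gamma$ is a compact hypersurface of $\R^d$, so it contains a point where $B\neq0$, for instance a point farthest from the origin.

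\begin{lemma}\label{generators}
For every $f\in C^\infty(\Gamma)$ one has $(\nabla f,B\nabla f)\in\mathfrak j$.
\end{lemma}

\begin{proof}
The equations $\Delta\alpha=0$ and $\partial_z\alpha|_{z=0}=0$ determine each Taylor coefficient of $\alpha$ in $z$ as a fixed linear differential operator applied to $\alpha|_\Gamma$. By Borel's lemma there is $\tilde f\in C^\infty(\T)$ whose Taylor coefficients are these operators applied to $f$. Its gradient in $\T$ belongs to $\X$. By Lemma \ref{runge}(i), this gradient is approximated along $\Gamma$, with all its derivatives, by fields $V_{g_\nu}\in\g$. So it lies in $\g$ by Lemma \ref{jets}. Since $\tilde f=f+O(z^2)$, its pair is $(\nabla f,B\nabla f)$.
\end{proof}

We now complexify $\mathfrak j$ and $\mathfrak s_1$. We use the fact that a polynomial in $\lambda\in\R$ with values in a linear subspace has all its coefficients in that subspace. For a real function $\vartheta\in C^\infty(\Gamma)$, for $e:=e^{i\lambda\vartheta}$ and for tangent fields $X,Y$, the Leibniz rule gives
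\begin{equation}\label{phase}
\begin{aligned}
[eX,\bar eY]&=-i\lambda\big(X(\vartheta)Y+Y(\vartheta)X\big)+[X,Y],\\
(eX)\bullet(\bar eY)&=-i\lambda\big(2X(\vartheta)Y+Y(\vartheta)X\big)+X\bullet Y .
\end{aligned}
\end{equation}

\begin{lemma}\label{seed}
One has $\mathfrak s_0=\mathrm{Vect}(\Gamma)$. Moreover, if $B(y_0)\neq0$, there is $v_0\in\mathfrak s_1$ with $v_0(y_0)\neq0$.
\end{lemma}

\begin{proof}
Let $a\in C^\infty(\Gamma)$ and $\eta:=\nabla\vartheta$. Take the bracket \eqref{bracket} of the pairs that Lemma \ref{generators} associates with $f=ae$ and $f=\bar e$. The exponentials cancel, and the result is a polynomial of degree at most three in $\lambda$. By \eqref{phase}, its coefficient of $\lambda^3$ is $-2i$ times
\[
\Big(a|\eta|^2\eta,\ a\big(2|\eta|^2B\eta+(B\eta\cdot\eta)\eta\big)\Big).
\]
This pair therefore belongs to $\mathfrak j$.

Take for $\vartheta$ the coordinates $y_l$ of a chart, smoothly extended to $\Gamma$. Set $\eta_l:=\nabla y_l$ and $\beta_l:=B\eta_l\cdot\eta_l/|\eta_l|^2$. For every $a$ compactly supported in the chart we obtain
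\begin{equation}\label{module}
\big(a\eta_l,\ a(2B\eta_l+\beta_l\eta_l)\big)\in\mathfrak j .
\end{equation}
The $\eta_l$ form a frame, so a partition of unity gives $\mathfrak s_0=\mathrm{Vect}(\Gamma)$.

Let $f$ be compactly supported in the chart, so that $\nabla f=\sum_l(\partial_lf)\eta_l$. Sum \eqref{module} over $l$ with $a=\partial_lf$, and subtract $(\nabla f,B\nabla f)$. This shows that
\[
v_0:=\sum_l(\partial_lf)\,(B\eta_l+\beta_l\eta_l)\in\mathfrak s_1 .
\]
If $B(y_0)\neq0$, we can choose the chart so that $\beta_1(y_0)\neq0$, since $B$ is symmetric. Choose $f$ equal to $y_1$ near $y_0$. Then $v_0\cdot\eta_1=2\beta_1|\eta_1|^2\neq0$ at $y_0$.
\end{proof}

\subsection{Order one}

Call a point of $\Gamma$ \emph{good} if it has a neighbourhood such that all tangent fields supported in this neighbourhood belong to $\mathfrak s_1$. We first show that the point $y_0$ of Lemma \ref{seed} is good.

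By \eqref{bracket} and Lemma \ref{seed}, $w\bullet v\in\mathfrak s_1$ for all $w\in\mathrm{Vect}(\Gamma)$ and $v\in\mathfrak s_1$. Choose $\vartheta$ such that $v_0(\vartheta)\neq0$ at $y_0$. We have
\[
(ev_0)\bullet v_0=e\,\big(-2i\lambda\,v_0(\vartheta)-\div v_0\big)\,v_0 .
\]
For any tangent field $Y$, the field $(\bar eY)\bullet((ev_0)\bullet v_0)$ is thus a polynomial in $\lambda$ with values in $\mathfrak s_1$. By \eqref{phase}, with $\lambda$ replaced by $-\lambda$, its coefficient of $\lambda^2$ is
\[
2v_0(\vartheta)\,\big(2Y(\vartheta)\,v_0+v_0(\vartheta)\,Y\big).
\]
The pointwise linear map $Y\mapsto2Y(\vartheta)v_0+v_0(\vartheta)Y$ has its eigenvalues among $v_0(\vartheta)$ and $3v_0(\vartheta)$. It is invertible near $y_0$, so $y_0$ is good.

Next let $V\in\g$ and $\psi:=e^V$. If $V'\in\g\cap\X_1$ has $1$-symbol $v$, then $\psi_*V'\in\g\cap\X_1$ has $1$-symbol $c\,(\psi|_\Gamma)_*v$, where $c:=\partial_z(z\circ\psi^{-1})|_\Gamma>0$. Hence $\psi$ maps good points to good points. Since $\mathfrak s_0=\mathrm{Vect}(\Gamma)$, these maps generate a group which acts transitively on each component of $\Gamma$. Each component contains a good point, so all points are good. A partition of unity gives $\mathfrak s_1=\mathrm{Vect}(\Gamma)$.

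\subsection{Higher orders}

Assume \eqref{allsymbols} for some $k\geq1$. By \eqref{symbol}, the bracket of an element of $\X_1$ with symbol $w$ and an element of $\X_k$ with symbol $w'$ lies in $\X_{k+1}$. Its symbol is
\[
S(w,w'):=[w,w']-\frac k2(\div w)\,w'+\frac1{k+1}(\div w')\,w .
\]
So $\mathfrak s_{k+1}$ contains $S(w,w')$ for all $w,w'$. For $f\in C^\infty(\Gamma)$ it therefore contains
\[
S(w,fw')-S(fw,w')=\Big(1+\frac k2\Big)\,w(f)\,w'+\Big(1+\frac1{k+1}\Big)\,w'(f)\,w .
\]
Let $a$ be compactly supported in a chart. Take $w'=a\,\partial_{y_l}$, and take $w=\partial_{y_l}$ and $f=y_l$ near $\supp a$. The right-hand side is then a positive constant times $a\,\partial_{y_l}$. Hence $\mathfrak s_{k+1}=\mathrm{Vect}(\Gamma)$.

This proves \eqref{allsymbols} and Proposition \ref{density}, and it completes the proof of Theorem \ref{main}. \qed

\section{Exact controllability of the fluid. Proof of Theorems \ref{exact} and \ref{negative}}\label{secexact}

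\subsection{Proof of Theorem \ref{exact}}

If $d=3$, let $m^\star:=0$. If $d=2$, let $m^\star$ be a closed form on $\overline{\F(0)}$ with the same periods as $u_0^\flat$ along the components of $\Gamma(0)$. Such a form exists because at least one component of $\partial\F(0)$ is not in $\Gamma(0)$. Let $u^\star$ be given by \eqref{ustar}. By assumption, $u_0-u^\star(0)$ is a gradient near $\Gamma(0)$ and $u_1-u^\star(T)$ is a gradient near $\Gamma(T)$.

It follows that $u_0=u^\star(0)+P_0m^0$ for some form $m^0$ on $\T$ which vanishes near $\Gamma(0)$. By Proposition \ref{exit}, $m^0$ is a finite sum of forms $m_l^0$ with $\psi_l(\supp m_l^0)\cap\overline{\F(0)}=\emptyset$, where $\psi_l\in G_0$. Following Coron's method, we remove each piece while it is outside the fluid. Consider
\begin{equation}\label{pieces}
\partial_tm_l+L_{E_tu}m_l=0,\quad m_l(0)=m_l^0,\qquad u=u^\star+P_t\Big(\sum_l\mu_l(t)m_l\Big)+\nabla\alpha_t[g].
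\end{equation}
The form $(\partial_t+L_u)u^{\star\flat}$ is exact, because $u^{\star\flat}$ is closed and $\partial_tu^\star$ is a gradient. Hence $(\partial_t+L_u)u^\flat-\sum_l\mu_l'm_l$ is exact in $\F(t)$. So $(u,g)$ is a fluid solution provided that
\begin{equation}\label{outside}
\supp m_l(t)\cap\overline{\F(t)}=\emptyset\quad\text{for all $l$ and all }t\in\supp\mu_l' .
\end{equation}

Choose a control in the model \eqref{model} whose flow goes to $\psi_1$, stays there for a while, returns to the identity, and does the same for $\psi_2,\psi_3,\dots$ Let $\mu_l$ pass smoothly from $1$ to $0$ during the stay at $\psi_l$. Compress this control and the $\mu_l$ into $[0,\delta]$, as in Section \ref{fast}, and extend them by $0$ to $[\delta,T/2]$. In the rescaled time the transporting field converges in $H^3$ to that of the model as $\delta\to0$. The flows then converge uniformly, and \eqref{outside} holds for small $\delta$. We obtain a fluid solution $(\bar u,\bar g)$ on $[0,T/2]$ which starts from $u_0$ and equals $(u^\star,0)$ for $t\geq\delta$.

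Now apply the construction of Section \ref{proofforce} on $[0,T/2]$, with \eqref{pieces} in place of \eqref{weber} and with $y:=\sum_l|m_l-\bar m_l|_s+|b|$. Estimates \eqref{ubar}--\eqref{boundy} are unchanged. They show that $E_t(u-\bar u)$ is as small as we wish in $L^1(0,T/2;H^3)$. The flows are thus uniformly close, and \eqref{outside} persists. This gives a controlled solution on $[0,T/2]$, starting from $u_0$, which near $T/2$ has the form
\begin{equation}\label{middle}
u=u^\star+\sum_jb_j\nabla\alpha_t[e_j],\qquad b(T/2)=0 .
\end{equation}
The system and the admissibility of $q$ are invariant under time reversal. In the same way we therefore get a controlled solution on $[T/2,T]$ which ends at $u_1$ and has the form \eqref{middle} near $T/2$, with the same $e_j$. On both sides \eqref{ode} is the same smooth ODE $b'=R_t(u^\star+\sum_jb_j\nabla\alpha_t[e_j])$. Hence the two solutions join smoothly. \qed

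\subsection{Proof of Theorem \ref{negative}}

The idea is that a vorticity which is flat on $\Gamma$ can mark the particles of $\Gamma$, while leaving their motion too regular to be arbitrary.

\medskip\noindent{\bf 1. The states.}
Let $\Gamma'(t)$ be a component of $\Gamma(t)$. Choose disjoint closed disks in $\F(0)$, with centres $x_i$ and radii tending to $0$, such that the set of limit points of $(x_i)$ is $\Gamma'(0)$. On the $i$-th disk take a smooth radial bump which is strictly decreasing along rays where it is positive. Choose the maxima of these bumps distinct, and so small that their sum $\omega_0$ converges in $C^\infty$. Then $\omega_0$ vanishes to infinite order on $\Gamma(0)$. Let $u_0$ be a state with vorticity $\omega_0$.

Let $\varphi_0$ be an orientation-preserving diffeomorphism of the curve $\Gamma'(0)$. It is the time-one map of a tangent field $w(\theta,y)$. Using the stream functions $\pm z\,w(\theta,y)$, cut off in a collar, we extend this isotopy to an area-preserving one, which ends at a map $\varphi$. Set
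\[
X:=\chi_T\varphi,\qquad u_1:=U(T)+P_T(X_*u_0^\flat).
\]
This state is compatible with $u_0$. Its vorticity vanishes to infinite order on $\Gamma(T)$ and equals $\omega_0\circ X^{-1}$ near $\Gamma'(T)$.

Suppose that a fluid solution joins $u_0$ to $u_1$, and let $Y_t$ be its flow near $\Gamma'(0)$. Then $\omega_0\circ Y_T^{-1}=\omega_0\circ X^{-1}$ near $\Gamma'(T)$. The points $x_i$ are the only local maxima of $\omega_0$ with positive value, and these values are distinct. Therefore $Y_T(x_i)=X(x_i)$ for large $i$, and by continuity
\begin{equation}\label{marked}
\chi_T^{-1}Y_T=\varphi_0\quad\text{on }\Gamma'(0).
\end{equation}

\medskip\noindent{\bf 2. Compactness.}
Let $A\in\mathbb N$, and consider all fluid solutions starting from $u_0$ with $\sup_t\|u(t)\|_{C^1}\leq A$. Near $\Gamma'$ their flows change the distance to $\Gamma'$ by a factor at most $C(A)$. Since $\omega_0$ is flat on $\Gamma'(0)$ and $|\curl u|\leq CA$, for every $k$ we have
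\begin{equation}\label{flat}
|\curl u(t,x)|\leq C(A,k)\,\dist(x,\Gamma'(t))^k\quad\text{in }\F(t).
\end{equation}

In a fixed collar which moves rigidly with $\Gamma'(t)$, write $u=\nabla^\perp\Psi$. Then $\Delta\Psi=\curl u$ and $|\nabla\Psi|\leq A$. Up to a constant, the trace of $\Psi$ on $\Gamma'(t)$ is a smooth function determined by $q$. Split $\Psi$ into the Green potential of $\curl u$ in the collar and a harmonic function. All derivatives of the harmonic part are bounded near $\Gamma'(t)$, by boundary regularity. The normal derivative of the Green potential at $y\in\Gamma'(t)$ is $\int\mathcal P(x,y)\curl u(t,x)\,dx$, where the Poisson kernel satisfies $|\partial_y^k\mathcal P(x,y)|\leq C_k|x-y|^{-1-k}$. By \eqref{flat}, we conclude that $\|u(t)\|_{C^k(\Gamma'(t))}\leq C(A,k)$ for every $k$.

Consequently the maps $\chi_T^{-1}Y_T|_{\Gamma'(0)}$ associated with these solutions lie in a compact subset $\mathcal K_A$ of $C^\infty(\Gamma'(0);\Gamma'(0))$. In this infinite-dimensional Fr\'echet manifold, compact sets have empty interior. By Baire's theorem, $\bigcup_A\mathcal K_A$ does not contain the open set of orientation-preserving diffeomorphisms. If $\varphi_0$ is chosen outside this union, \eqref{marked} is impossible. \qed

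\end{document}
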